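\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf Step #1}}

\begin{document}

\begin{center}
{\LARGE\bf Density of rational curves\\[2mm] on hyperk\"ahler manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
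\end{center}

\begin{abstract}
Let $M$ be a projective irreducible holomorphically symplectic manifold with $b_2\geq 7$. We prove that any finite collection of non-empty subsets of $M$, open in the classical topology, is met by a single irreducible rational curve, and that this curve can be chosen to rule a divisor. In particular, uniruled divisors are dense in $M$. There is no assumption on the deformation type, the polarization or the Picard number. The curves are obtained by smoothing very long chains of rational curves which live on other deformations of $M$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Rational curves and uniruled divisors: an introduction}

By a theorem of Bogomolov and Mumford \cite{MM}, a projective K3 surface contains a rational curve. It contains infinitely many: this was completed by Chen, Gounelas and Liedtke \cite{CGL}, after work of many authors, including \cite{BT} and \cite{LL}. Chen and Lewis \cite{CL} showed that on a very general projective K3 surface these curves are dense in the classical topology.

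In higher dimension, Amerik and Verbitsky \cite{AV1} studied deformations of rational curves on hyperk\"ahler manifolds, and used the curves of negative square to describe the K\"ahler cone. A projective manifold of Picard number one has no curves of negative square. Still, every projective hyperk\"ahler manifold is expected to contain infinitely many uniruled divisors. Charles, Mongardi and Pacienza \cite{CMP} constructed such divisors on most deformations of Hilbert schemes of K3 surfaces. Mongardi and Pacienza \cite{MP} obtained density in the classical topology in some cases, and Zariski density was studied by Beri, Mongardi and Pacienza \cite{BMP}. The existence results in these papers start from explicit models of the known deformation types.

We prove density for every projective hyperk\"ahler manifold with $b_2\geq 7$, and in a stronger form. A hyperk\"ahler manifold is not uniruled, but we show that, up to an arbitrarily small error, it behaves as if it were rationally connected.

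\subsection{Hyperk\"ahler manifolds}

\begin{definition}
In this paper a {\bf hyperk\"ahler manifold} is a simply connected compact K\"ahler manifold $M$, of dimension $2n$, such that $H^{2,0}(M)$ is generated by a symplectic form $\Omega$. A {\bf rational curve} is the image of a non-constant map $\P^1\to M$; in particular, it is irreducible.
\end{definition}

We write $q$ for the Beauville-Bogomolov-Fujiki form on $\Lambda=H^2(M,\Z)$, and use it to identify $H_2(M,\Q)$ with $\Lambda_\Q$. The {\bf period} of a class $\gamma$ is $\per(\gamma)=\int_\gamma\Omega$. A real class has type $(1,1)$ exactly when its period vanishes. The {\bf period plane} is $\langle\operatorname{Re}\Omega,\operatorname{Im}\Omega\rangle\subset\Lambda_\R$. It is rational exactly when the Picard number takes its {\bf maximal} value $b_2-2$. Topological terms refer to the classical topology.

\subsection{Main results}

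\begin{theorem}\label{main}
Let $M$ be a projective hyperk\"ahler manifold with $b_2(M)\geq 7$, and $W_1,\dots,W_k\subset M$ non-empty open subsets. Then there is a rational curve in $M$ which meets every $W_i$ and whose deformations cover a divisor.
\end{theorem}

\begin{proof} See Subsections \ref{nonmax} and \ref{max}. \end{proof}

\begin{corollary}
Let $M$ be as above.
\begin{enumerate}
\item[(i)] The union of the uniruled divisors of $M$ is dense. In particular, there are infinitely many of them.
\item[(ii)] $M$ is a Hausdorff limit of rational curves.
\item[(iii)] For each $k$, the $k$-tuples of points which are rationally equivalent to each other are dense in $M^k$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (ii), take a finite cover of $M$ by small balls as the $W_i$. The rest is immediate.
\end{proof}

\begin{remark}
All known hyperk\"ahler manifolds have $b_2\geq 7$. Our argument leaves open the hypothetical cases $b_2\leq 6$. It uses recent preprints on Lagrangian fibrations, notably the proof of the SYZ conjecture; what we need from them is stated in Theorem \ref{fibr}. Projectivity cannot be dropped, since a very general hyperk\"ahler manifold contains no curves.
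\end{remark}

The idea of the proof is the following. A rational curve on a manifold $X_0$ does not deform to a nearby manifold $X_t$ where its period is non-zero. It does deform if we allow a pole, whose residue is this period. A chain of rational curves attached to a given curve therefore acts on it as a pole, and by varying the chain we obtain a dense set of residues. With enough chains attached, the curve moves almost as freely as a very free curve. The main technical point is to smooth chains of arbitrary length with uniform estimates (Sections \ref{nodes} and \ref{chains}). Two group actions, those of the monodromy and of the automorphisms, spread this local picture over $M$. Finally, several such configurations are joined so that their total class is a multiple of the polarization, and the last pole disappears (Section \ref{final}).

Several ideas are borrowed. Attaching teeth to free a curve goes back to \cite{KMM}, and smoothing chains on K3 surfaces to \cite{MM} and \cite{LL}. The use of monodromy orbits to transport a property from special complex structures is taken from \cite{V2} and \cite{KLV}. Proposition \ref{system}(b) imitates the covering property of the blenders of \cite{BD}. The twisting argument in Subsection \ref{max} follows \cite{BT}.

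\section{Monodromy, Lagrangian fibrations and automorphisms}

\subsection{Known results}

All deformations of $M$ are marked, and are taken in one connected component of the Teichm\"uller space.

\begin{theorem}[Global Torelli theorem; \cite{V1}, \cite{Ma}]\label{torelli}
The monodromy group has finite index in $O(\Lambda)$. If a monodromy operator $\gamma$ takes $H^{2,0}(X)$ to $H^{2,0}(X')$, there is a bimeromorphic map $X\dashrightarrow X'$ which acts on $H^{2,0}$ as $\gamma$ does. If $\gamma$ also takes a K\"ahler class to a K\"ahler class, it is induced by an isomorphism.
\end{theorem}

\begin{theorem}[\cite{AV1}, \cite{AV2}]\label{mbm}
The hyperplanes orthogonal to the MBM classes of type $(1,1)$ cut the positive cone into chambers. The K\"ahler cone is one of them, and each of them is the K\"ahler cone of a birational model, up to monodromy. If $b_2\geq 5$, there is $m_0$ such that $-m_0\leq q(z)<0$ for all primitive MBM classes $z\in\Lambda$.
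\end{theorem}

Let $s$ be a local holomorphic section of a family of complex tori. Write $s=\sum s_ie_i$, where the $e_i$ form a basis of the lattices. The real analytic functions $s_i$ are the {\bf Betti coordinates} of $s$. The form $\nabla s=\sum ds_i\otimes e_i=ds-\sum s_i\,de_i$ is complex linear. For a section over a disc, Taylor's formula shows that, as $|\nu|\to\infty$ along a suitable subsequence of any given sequence of integers,
\begin{equation}\label{line}
\nu\, s(z+w/\nu)\longrightarrow \text{const}+w\,\nabla s(z)
\end{equation}
locally uniformly in $w\in\C$. The same holds for a convergent sequence of sections.

\begin{theorem}\label{fibr}
Let $X$ be a projective hyperk\"ahler manifold and $f\neq 0$ a nef integral class with $q(f)=0$.
\begin{enumerate}
\item[(i)] The class $f$ defines a Lagrangian fibration $\pi$ (\cite{EM}, \cite{OA1}). Its base is $\P^n$ (\cite{OA2}), and it has no multiple fibers in codimension one (\cite{KOS}, \cite{KV}).
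\item[(ii)] The monodromy invariants in $H^2$ of a smooth fiber have rank one (\cite{Og}). The fibration is isotrivial or has maximal variation (\cite{Ba}).
\item[(iii)] Suppose that the general fiber over a component of the discriminant is reduced. Then it is ruled by rational curves which are immersed or have one ordinary cusp. The local monodromy on $H^1$ is either unipotent, or of finite order with exactly two eigenvalues different from $1$, which are non-real and conjugate (\cite{HO}, \cite{Ki}).
\item[(iv)] A parabolic automorphism fixing $f$ has a power $g$ which acts on the smooth fibers by translations. Viewing $g$ as a section, $\nabla g$ is invertible at a general point of $\P^n$ (\cite{AV3}, \cite{AC}).
\end{enumerate}
\end{theorem}

We call $g$ as in (iv), unipotent on $H^2$, a {\bf translation} of $\pi$.

\subsection{Admissible and round manifolds}

Until Subsection \ref{max}, $M$ is a hyperk\"ahler manifold with $b_2\geq 7$ and non-maximal Picard number, not necessarily projective. Let $\Pi$ be its period plane. The space $\Pi\cap\Lambda_\Q$ has dimension at most one, so its orthogonal complement $\Lambda'\subset\Lambda$ has rank at least $6$.

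\begin{definition}
A deformation of $M$ is {\bf admissible} if its period plane contains $\Pi\cap\Lambda_\Q$. It is {\bf round} if it is projective, its Picard lattice has rank $3$, represents zero and contains no MBM classes, and its rational transcendental Hodge structure has only scalar endomorphisms.
\end{definition}

The group $G=SO^\circ(\Lambda'_\R)$ acts transitively on the admissible periods. They form either the whole period domain or a totally real submanifold of maximal dimension. The same holds in the locus where a given sublattice of $\Lambda'$ of signature $(1,*)$ has type $(1,1)$. Thus admissible points can be chosen outside any countable union of proper complex analytic subsets of such a locus.

\begin{lemma}\label{round}
Let $X$ be admissible and $\beta\in H^{1,1}(X,\Q)$, $q(\beta)>0$. Then $X$ has arbitrarily small admissible round deformations on which $\beta$ has type $(1,1)$. In particular, round manifolds are dense among the admissible ones.
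\end{lemma}

\begin{proof}
Take $\beta$ integral. By quadratic reciprocity there is a prime $p$, not dividing the discriminant of $\Lambda'$, such that $-mq(\beta)$ is a non-residue modulo $p$ for $1\leq m\leq m_0$. The space $\beta^\bot\subset\Lambda'/p\Lambda'$ is non-degenerate of dimension at least $5$, so it contains a totally isotropic plane.

Choose $f_0,e_0\in H^{1,1}(X,\R)$ with $q(f_0)=0$ and $\beta,f_0,e_0$ independent. By Meyer's theorem and weak approximation on a quadric, there are $f,e\in\Lambda'$, with $q(f)=0$, whose directions are close to those of $f_0,e_0$ and whose reductions span our plane. Every value of $q$ on $N=\Lambda\cap\langle\beta,f,e\rangle_\Q$ is congruent to some $x^2q(\beta)$ modulo $p$. Hence $N$ contains no MBM classes. There are admissible periods orthogonal to $N$ and close to that of $X$, and a very general one is round.

The last assertion follows by first approximating a K\"ahler class by a rational class $\beta\in\Lambda'_\Q$.
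\end{proof}

On a round manifold $X$ the K\"ahler cone equals the positive cone, and the image of $\operatorname{Aut}(X)$ has finite index in $O(\Pic X)$. So $X$ has infinitely many Lagrangian fibrations, each with a translation. Any two of them define a finite map $X\to\P^n\times\P^n$.

\begin{lemma}\label{simple}
A Lagrangian fibration $\pi$ on a round manifold has non-empty discriminant and reduced fibers in codimension one. It has maximal variation, and its very general fiber $F$ is simple.
\end{lemma}

\begin{proof}
There are no effective divisors of negative square. By Zariski's lemma the preimage of a prime divisor of $\P^n$ is therefore irreducible, and it is reduced by Theorem \ref{fibr}(i).

Let $\mathbf G$ be the Zariski closure of the monodromy on $V=H^1(F,\Q)$. It is generated by local monodromies. It is non-trivial, by the invariant cycle theorem and $b_1(X)=0$, so the discriminant is non-empty. If all local monodromies are unipotent, $\mathbf G$ is connected. Then it is infinite and fixes $NS(F)$, and we conclude by Theorem \ref{fibr}(ii).

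Otherwise some local monodromy has a simple eigenvalue. The center of $\operatorname{End}_{\mathbf G}(V)$ consists of Hodge endomorphisms, and is a field by Theorem \ref{fibr}(ii). It acts on $H^1(\P^n_\circ,V)$, where $\P^n_\circ$ is the set of regular values. The weight two part of this group is a subquotient of $H^2(X,\Q)$ containing the transcendental part, which the center must then preserve. So the center is $\Q$. Hence $V_\C$ is isotypic, and the simple eigenvalue makes it irreducible. In particular $\mathbf G$ is infinite, since otherwise it would preserve $H^{1,0}(F)$. Thus the variation is maximal.

The isotypic components of the semisimple group $\mathbf G^\circ$ have dimension at least $2$. An element permuting them non-trivially has the eigenvalue $-1$, or has at least four eigenvalues different from $1$. No local monodromy does this. So $V_\C=V'\otimes V''$, where $\mathbf G^\circ$ acts irreducibly on $V'$ and trivially on $V''$. If $\dim V''>1$, some local monodromy of finite order has the form $\gamma'\otimes\gamma''$ with $\gamma''$ non-scalar. Its spectrum forces $\dim V'=\dim V''=2$. Then $n=2$ and $\mathbf G^\circ_\C=SL_2$, so the variation is at most one-dimensional, a contradiction. Hence $\mathbf G^\circ$ is irreducible on $V_\C$, and $F$ is simple.
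\end{proof}

\subsection{Two density statements}

For $r=1$ the following is proved in \cite{AV3}.

\begin{lemma}\label{ergodic}
If $X$ is round, $\operatorname{Aut}(X)$ acts ergodically on $X^r$ for every $r$, with respect to the volume defined by $\Omega$.
\end{lemma}

\begin{proof}
Let $g$ be a translation of $\pi$. By Theorem \ref{fibr}(iv), for almost all $x_1,\dots,x_r\in\P^n$ the Betti coordinates of $g$ at these points, together with $1$, are independent over $\Q$. So an invariant measurable function factors, almost everywhere, through $\pi^r$. The same holds for a second fibration $\pi'$. Since $(\pi,\pi')$ is finite and surjective, the function is constant.
\end{proof}

Let $\overline{\mathbb H}$ be the projectivization of the closed positive cone of $M$. It is a hyperbolic space with its boundary sphere.

\begin{lemma}\label{ratner}
Let $U$ be a non-empty open set of admissible periods, $C\subset\Lambda_\R$ a compact set of classes of positive square, and $\mathcal N\subset\overline{\mathbb H}$ a neighbourhood of a boundary point. There is a monodromy operator $\gamma$ such that $\gamma\Pi\in U$ and all $(1,1)$-classes of $M$ in $\gamma^{-1}C$ lie in $\mathcal N$.
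\end{lemma}

\begin{proof}
Let $\Gamma$ be the intersection of the monodromy group with $G$, and $H=SO^\circ(\Pi^\bot)$. A proper connected subgroup of $G$ containing $H$ preserves $\Pi$ or is the connected stabilizer of a vector in $\Pi\cap\Lambda'_\R$. None of these is defined over $\Q$. By Ratner's theorem \cite{Ra}, $\Gamma H$ is dense in $G$; this is the argument of \cite{V2}.

Let $N\subset H$ be a one-parameter unipotent subgroup. For $h\in H$, the closure of $\Gamma hNh^{-1}$ is $\Gamma L_h$, where $L_h$ belongs to a countable family of closed connected subgroups \cite{Ra}. Suppose $L_h\neq G$ for all $h$ in an open set. By Baire's theorem, one such subgroup contains all $hNh^{-1}$, hence $H$, which is impossible. So $\Gamma hN$ is dense for a dense set of $h$.

Choose a non-empty relatively compact open set $\mathcal G\subset G$ with $\mathcal G\Pi\subset U$, and a K\"ahler class $\omega_*$. Choose $h$ with $\Gamma hN$ dense and with the horocycle $hN\omega_*$ in a very small neighbourhood of our boundary point. There are $\gamma\in\Gamma$ and $h'\in hN$ with $\gamma h'\in\mathcal G$. Then $\gamma\Pi\in U$, and the $(1,1)$-classes in $\gamma^{-1}C\subset h'\mathcal G^{-1}C$ are at bounded hyperbolic distance from $h'\omega_*$. Hence they lie in $\mathcal N$.
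\end{proof}

\section{Nodes between rational curves}\label{nodes}

\subsection{Regular curves and residues}

A general rational curve ruling a divisor $D$ moves in a family $u_b\colon\P^1\to X$, where $b$ runs through a ball $B$ of dimension $2n-2$ \cite[Section 4]{AV1}. For a section $\xi$ of $u_b^*TX$, the holomorphic form $\Omega(du_b,\xi)$ on $\P^1$ vanishes. So the tangent hyperplane to $D$ at a general point $u_b(z)$ is the $\Omega$-orthogonal $u_b'(z)^\bot$.

\begin{definition}
A {\bf regular curve} is an immersion $\P^1\to X$ with normal bundle $\cO^{2n-2}\oplus\cO(-2)$. A {\bf node} between curves $u,v$ is a pair $(z,\tilde z)$ with $u(z)=v(\tilde z)$ and $\Omega(u'(z),v'(\tilde z))\neq 0$.
\end{definition}

A regular curve rules a divisor, and $(b,z)\mapsto u_b(z)$ is an immersion. Conversely, a general immersed curve ruling a divisor is regular: the symplectic bundle $u'^\bot/u'$ is generically generated by sections, hence trivial. The inequality in the definition of a node says that each curve is transversal to the hypersurface swept out by the other.

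In Darboux coordinates, a holomorphic map from an annulus $\{xy=s,\ |x|,|y|<\rho\}$ has the form $c+A(x)+\tilde A(y)$, with $A=\sum_{j\geq1}A_jx^j$ and $\tilde A=\sum_{j\geq 1}\tilde A_jy^j$. For a primitive $\vartheta$ of $\Omega$, define the {\bf residue} of this neck as
\begin{equation}\label{res}
\tau=-\oint_{|x|=\text{const}}\vartheta=2\pi i\sum_{j\geq 1}j\,s^j\,\Omega(A_j,\tilde A_j).
\end{equation}
Near a node $\Omega(A_1,\tilde A_1)\neq0$, so $s$ is a holomorphic function of $(\tau,A,\tilde A)$, equal to $\tau$ times a unit. If the $y$-side of the neck is closed by a holomorphic disc, Stokes' formula shows that $\tau$ is the period of the class of this disc.

\subsection{Translates of a ruled divisor}

Let $X$ be round, $g$ a translation of a fibration $\pi$, and suppose that $D$ dominates $\P^n$. For general $(b,z)$, the fiber $F_x$ over $x=\pi u_b(z)$ is smooth and $\pi_*u_b'(z)\neq0$. The pairs $(\tilde b,\tilde z)$ near $(b,z)$ with $\pi u_{\tilde b}(\tilde z)=x$ form a smooth germ $\Theta(b,z)$ of dimension $n-1$. We identify it with a branch of $D\cap F_x$. Denote by $L(b,z)$ the complex one-parameter group of translations of $F_x$ generated by $\nabla g(\pi_*u_b'(z))$.

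\begin{lemma}\label{generic}
Let $b_0$ be very general, and $Z\subset\P^1$ a small disc around a general point. For all $b$ close to $b_0$ the following holds.
\begin{enumerate}
\item[(i)] For $z\in Z$, the map $\Theta(b,z)\to\P(T_x\P^n)$ sending $(\tilde b,\tilde z)$ to $[\pi_*u'_{\tilde b}(\tilde z)]$ is \'etale.
\item[(ii)] The projections to $T_bB$ of the tangent spaces to $\Theta(b,z)$, $z\in Z$, span $T_bB$.
\item[(iii)] $L(b,z)$ has dense orbits for a dense set of $z\in Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $\Omega$ identifies $T_x\P^n$ with the cotangent space to $F_x$, and the map in (i) with the Gauss map of $D\cap F_x$. This is generically finite when $F_x$ is simple, so (i) follows from Lemma \ref{simple}.

The subspaces in (ii) are Lagrangian in $T_bB\cong u'^\bot/u'$. If they do not span, they have a common non-zero vector. The corresponding first order deformation does not move the curve $\pi u_b(Z)$, hence does not move its tangent line at $x$. This contradicts (i).

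Over the curve $\pi u_{b_0}$ we have a non-isotrivial family of generically simple abelian varieties, with a non-torsion section $g$. By Andr\'e's theorem \cite{An}, the Zariski closure of the affine monodromy of its Betti coordinates contains all translations. So these coordinates satisfy no real affine relation on $Z$. Equivalently, finitely many of the lines $L(b_0,z)$ span $\R^{2n}$ in Betti coordinates, and this persists for $b$ near $b_0$. A non-zero rational covector therefore kills $L(b,z)$ only for $z$ in a proper real analytic subset of $Z$. Now apply Baire's theorem.
\end{proof}

\begin{lemma}\label{cross}
Suppose that $L(b,z)$ has dense orbits, and let $E\subset B\times\P^1$ be an open set meeting $\Theta(b,z)$. For all $b'$ close to $b$ and all $\nu$ with $|\nu|$ large, $u_{b'}$ has a node with a curve $g^\nu u_{\tilde b}$, at points $(z',\tilde z)$ with $z'$ close to $z$ and $(\tilde b,\tilde z)\in E$.
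\end{lemma}

\begin{proof}
No orbit of $L(b,z)$ lies in $D$, so the orbits are transversal to $\Theta$ at some point of $E\cap\Theta$. By density and compactness, every sufficiently large disc in any orbit crosses $\Theta$ transversally near this point. By \eqref{line}, the maps $w\mapsto g^{-\nu}u_{b'}(z+w/\nu)$ accumulate only on parametrized orbits as $b'\to b$ and $|\nu|\to\infty$. Hence they cross transversally the piece of $D$ parametrized by $E$.
\end{proof}

\subsection{Existence of regular curves}

\begin{proposition}\label{regular}
There is an admissible round manifold $X_0$ containing a regular curve of a class $\beta$ with $q(\beta)>0$.
\end{proposition}

\begin{proof}
{\bf Step 1.} Let $X$ be admissible and round. By Lemma \ref{simple} and Theorem \ref{fibr}(iii), the singular fibers of one of its fibrations give a ruled divisor. Its curves $u_b$ have an isotropic class $\beta_1$, and are immersed or have one ordinary cusp. Let $g$ be a translation of another fibration. Lemmas \ref{generic} and \ref{cross} give a node $(z,\tilde z)$ between $u=u_b$ and $v=g^\nu u_{\tilde b}$, with $(\tilde b,\tilde z)$ close to $(b,z)$. Put $\beta=\beta_1+g^\nu\beta_1$; then $q(\beta)>0$.

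By \eqref{res}, a deformation of the stable map $u\cup v$ smooths the node exactly when $\per(\beta_1)\neq0$. In particular, it moves in $X$ in a family of dimension $2n-2$. It therefore deforms over the whole hypersurface $\{\per(\beta)=0\}$ of the Kuranishi space (\cite[Section 4]{AV1}, \cite[Section 3]{CMP}). On a general fiber the deformed curves are irreducible. They cover a divisor, because the evaluation map stays quasi-finite near a general point of $u$. It remains to arrange that they are immersed. Regular curves of class $\beta$ will then exist off a proper analytic subset of our hypersurface, and Lemma \ref{round} will finish the proof.

\step{2.} Suppose that $u$ has a cusp, at the point $\zeta=0$. Then $u^*TX=\cO(3)\oplus\cO^{2n-2}\oplus\cO(-3)$. Let $\kappa_b\colon H^1(TX)\to H^1(u_b^*TX)=\C^2$ be the restriction. A simple pole at $z$ in the direction of $v$ defines a line $e_z\subset\C^2$, and distinct points $z$ give distinct lines. We claim that if the cusp persists on a component of the deformation space of $u\cup v$ dominating our hypersurface, then
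\begin{equation}\label{bad}
\kappa_b(\beta^\bot)\subset e_z,
\end{equation}
where $\beta^\bot$ denotes the tangent space to the hypersurface.

Take an arc in this component whose image $t$ in the Kuranishi space has a given tangent direction. Let $s$ be the smoothing parameter. Restrict the deformed maps to the complement of a disc around $z$, and let $d$ be their distance to the family of all reparametrizations of the curves $u_{b'}$. Suppose that $d/(|s|+|t|)$ is unbounded. Dividing the difference by $d$ and passing to a limit, we get a section $\xi$ of $u^*TX$ which is not tangent to this family. Since the cusp persists, $\xi'(0)\in\C u''(0)$. The sections tangent to the family satisfy this condition too. They have codimension one, with complement spanned by $u'/\zeta$, which violates it because the cusp is ordinary. This is a contradiction. So $d=O(|s|+|t|)$. Dividing by $|s|+|t|$ instead, we get a solution of the linearized problem with a simple pole at $z$. This gives \eqref{bad}.

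\step{3.} The differential of $\per(\beta_1)$ factors through $\kappa_b$, so $\kappa_b(\beta^\bot)\neq 0$. If $\kappa_b$ has rank one for general $b$, we choose $z$ with $e_z\neq\operatorname{im}\kappa_b$; the same inequality then holds at $(\tilde b,\tilde z)$. If it has rank two, it is surjective on $(\beta_1+g^{\pm\nu}\beta_1)^\bot$ unless $g^{\pm\nu}\beta_1$ lies in a certain plane containing $\beta_1$. This excludes finitely many $\nu$. For any other $\nu$ we move the node so that both $b$ and $\tilde b$ are general. In either case \eqref{bad} fails for both $u$ and $v$, and both cusps disappear.
\end{proof}

\subsection{A finite supply of nodes}

Fix $X_0$, $\beta$ and the family $u_b$ of regular curves. Let $u=u_{b_0}$ with $b_0$ very general, and let $N_u$ be its normal bundle. The {\bf residue} of a meromorphic section $\xi$ of $N_u$ at a simple pole is $2\pi i\operatorname{Res}\Omega(du,\xi)$. This is the linearization of \eqref{res}.

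\begin{proposition}\label{system}
Let $r\geq1$. There are discs $Z^+,Z^-\subset\P^1$ with disjoint closures, distinct points $w_1,\dots,w_r$ outside them, an arbitrarily small closed ball $K\subset B$ centered at $b_0$, and a finite set $J\subset\operatorname{Aut}(X_0)$, with the following properties.
\begin{enumerate}
\item[(a)] The classes $\beta+j\beta$, $j\in J$, span $\Pic(X_0)_\Q$.
\item[(b)] For all $b\in K$ and $j\in J$, the curve $u_b$ has a node in $Z^+\times Z^+$ with some $ju_{\tilde b}$, and $ju_b$ has a node in $Z^-\times Z^-$ with some $u_{\tilde b}$. In both cases $\tilde b$ lies in the interior of $K$.
\item[(c)] The curve $u$ has nodes of the first kind in (b) at distinct points $z_1,\dots,z_m$, such that the following holds for every real line $\ell\subset\C$. Consider the sections of $N_u$ with at most simple poles at the $z_e$, in the directions of the attached curves and with residues in $\ell$. They realize all collections of $1$-jets at $w_1,\dots,w_r$.
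\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1.} As $q(\beta)>0$, the divisor $D$ dominates the base of every fibration and is not periodic under any translation. Choose fibrations $\pi,\pi'$ with translations $g,g'$. Replacing $\pi'$ by $\pi'\circ g^\nu$, we may assume that $D$ is not in the ramification locus of $(\pi,\pi')$. Choose $Z^\pm$ as in Lemma \ref{generic} for both fibrations, with $\nabla g,\nabla g'$ invertible there. Choose the $w_i$ so that $(\pi,\pi')$ is unramified at $u(w_i)$. The set $J$ will consist of large powers of $g$ and $g'$. Any three powers of $g$ give (a).

\step{2.} Let $b\in K$. There is $z\in Z^\pm$ such that $L(b,z)$ has dense orbits and the projection of $\Theta(b,z)$ meets the interior of $K$. Indeed, if $b\in\partial K$, then by Lemma \ref{generic}(ii) this projection is transversal to $\partial K$ for an open dense set of $z$. By Lemma \ref{cross} and compactness of $K$, (b) holds for all sufficiently large powers of $g$, and likewise of $g'$.

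\step{3.} Consider the pairs $(z,[v])$ formed by a node on $u$ and the direction of the attached curve. As $\nu\to\infty$, the direction of $g^\nu u_{\tilde b}$ at $\tilde z$ tends to the vertical direction $\nabla g(\pi_*u'_{\tilde b}(\tilde z))$. By Lemmas \ref{generic}(i) and \ref{cross}, the closure of our set of pairs contains open subsets $E\subset\P(u^*\ker d\pi)$ and $E'\subset\P(u^*\ker d\pi')$. We may assume that $\alpha_0=\Omega(du,\cdot)$ does not vanish on them. Condition (c) is open in the pairs and in $\ell$, and the lines $\ell$ form a circle. So it suffices to prove it for one $\ell$ at a time, allowing poles at all pairs in $E\cup E'$.

Suppose that the real part of a complex linear functional $\varphi$ on the jets kills all our sections. Then $\varphi$ kills $H^0(N_u)$. By Serre duality, it is given by the polar parts at the $w_i$ of a meromorphic section $\alpha$ of $K_{\P^1}\otimes N_u^*$ with no other poles. The space $H^1(N_u)$ is dual to $\C\alpha_0$, so any two pairs are the poles of a section with prescribed opposite residues. The residue theorem shows that $\operatorname{Re}\big(\theta\,\alpha(v)/\alpha_0(v)\big)$ is constant on $E\cup E'$, for some $\theta\in\C^*$ depending on $\ell$. Hence the holomorphic function $\alpha/\alpha_0$ is locally constant on $E$ and on $E'$. By analytic continuation, $\alpha$ is a constant multiple of $\alpha_0$ on each of $\ker d\pi$ and $\ker d\pi'$. These two spaces span the tangent space near $u(w_i)$. So $\alpha$ has no poles, and $\varphi=0$.
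\end{proof}

\section{Smoothing long chains}\label{chains}

We fix $r$ and the data of Proposition \ref{system}. Let $X_t$ be the Kuranishi family of $X_0$, with symplectic forms $\Omega_t$ and periods $\per_t$ holomorphic in $t$. Darboux charts are chosen holomorphically in $t$.

\subsection{The gluing equations}

Take disjoint discs $D_0,\dots,D_a\subset\P^1$, each mapped by $u_b$ into a Darboux chart. Let $\Sigma$ be the complement of the concentric discs of half the radius. On $\Sigma\cap D_i$, a holomorphic map $\Sigma\to X_t$ close to $u_b$ has a Laurent decomposition $h_i+P_i$. Here $h_i$ is holomorphic in $D_i$, and the {\bf polar part} $P_i$ is holomorphic outside the smaller disc and vanishes at infinity. We use uniform norms. Let $x$ be the coordinate in $D_0$, and fix a vector $v$ with $\Omega(u_b',v)\neq0$ at $x=0$.

\begin{lemma}\label{one}
For small $t$ and $P=(P_1,\dots,P_a)$ there is a map $R(b,t,P)\colon\Sigma\to X_t$, holomorphic in all arguments, with $R(b,0,0)=u_b$. Its polar parts are the given $P_i$ and a multiple of $v/x$ in $D_0$. If $\sum_{i\geq1}\oint_{\partial D_i}R^*\vartheta=\per_t(\beta)$, then $R$ extends holomorphically over $D_0$.
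\end{lemma}

\begin{proof}
Holomorphic maps from $\Sigma$ which are continuous up to the boundary form a Banach manifold. The differential of the map taking polar parts has kernel $H^0(u_b^*TX_0)$, of dimension $2n+1$. Its cokernel is $H^1(u_b^*TX_0)$, which is spanned by $v/x$. To remove the kernel, we require $2n+1$ suitable coordinates of values at fixed points to be the same as for $u_b$. The implicit function theorem gives $R$.

Since $R^*\Omega_t=0$, Stokes' formula gives $\sum_{i\geq0}\oint_{\partial D_i}R^*\vartheta=\per_t(\beta)$. The term with $i=0$ is a non-zero multiple of the coefficient of $v/x$.
\end{proof}

As $K$ is small, the same $D_0$, $v$ and normalization serve for all $b$ near $K$. We choose them away from $Z^\pm$ and the $w_i$. The lemma applies equally to the curves $ju_b$.

A sequence $j_1,j_2,\dots$ in $J$ is called a {\bf word}. It describes a {\bf chain} of curves taken in turn from the families $j_1u_b,\ u_b,\ j_2u_b,\ u_b,\dots$. We attach $m$ chains to a curve $u_b$, called the {\bf root}, near the nodes of Proposition \ref{system}(c). The node at which a chain enters its $i$-th curve has {\bf level} $i$. Given numbers $\tau_1,\dots,\tau_m$, we prescribe for the node of level $i$ on the chain $e$ the residue
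\begin{equation}\label{flow}
\tau_{e,i}=\tau_e-\per_t(\text{sum of the classes of the first $i-1$ curves}).
\end{equation}

The {\bf state} of a node is $y=(z,\tilde z,\tilde b,A,\tilde A)$. It consists of the two points, the parameter of the next curve, and the two functions in \eqref{res}. A {\bf joint} consists of the following data:
\begin{itemize}
\item a ball $Q\subset B$, and a node depending holomorphically on the parameter $b\in 4Q$ of the preceding curve, with state $y^0(b)$;
\item a Darboux chart at this node, and a disc around it on each of the two curves;
\item a closed ball $Y$ in the Banach space of states, with $y^0(4Q)\subset\frac12Y$.
\end{itemize}
Multiples of a ball are concentric with it. The functions $A,\tilde A$ are taken on discs much smaller than those of the joint. We take $Y$ so small that on $2Y$ we have $\tilde b\in K$, $\Omega(A_1,\tilde A_1)\neq0$, and the discs are mapped into the chart.

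By Proposition \ref{system}(b) we can fix finitely many joints such that, for each pair of consecutive families, their balls $Q$ cover $K$. The incoming and outgoing discs on a curve are disjoint, since one lies in $Z^+$ and the other in $Z^-$. At level $1$ we use $m$ joints centered at the nodes of Proposition \ref{system}(c).

Suppose that joints and states are assigned to the nodes. By \eqref{res} and \eqref{flow}, each state determines a smoothing parameter $s$. It thus determines polar parts $\tilde A(s/(\zeta-z))$ and $A(s/(\zeta-\tilde z))$ on the two curves. Apply Lemma \ref{one} to every curve, and let $h,\tilde h$ be the holomorphic parts at a node. The two maps glue along the neck $xy=s$ if
\[
h(z)=\tilde h(\tilde z),\qquad A(x)=h(z+x)-h(z),\qquad \tilde A(y)=\tilde h(\tilde z+y)-\tilde h(\tilde z).
\]
When $t$ and the residues vanish, these equations have the solution $y^0(b)$. It is non-degenerate, by transversality at a node. Suppose now that $t$ and all residues are at most $\delta$ in absolute value. The equations then change by holomorphic terms of size $O(\delta)$, and we solve them by the implicit function theorem.

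Write $y_i\in Y_i$ for the $m$-tuple of states of level $i$, with the maximum norm. Write $b_i$ for the parameters of the preceding curves, which are part of $y_{i-1}$, or equal the parameter $b$ of the root if $i=1$. Put $\lambda=(t,b,\tau_1,\dots,\tau_m)$. The gluing equations become
\begin{equation}\label{eq}
y_i=\Phi_i(\lambda,y_{i-1},y_{i+1}).
\end{equation}
The map $\Phi_i$ is holomorphic, and is defined when $b_i\in4Q_i$. By Cauchy's estimates,
\begin{equation}\label{est}
\|\Phi_i-y^0(b_i)\|\leq L_0\delta,\qquad
\Big\|\frac{\partial\Phi_i}{\partial y_{i+1}}\Big\|\leq L_0\delta,\qquad
\Big\|\frac{\partial\Phi_i}{\partial(\lambda,y_{i-1})}\Big\|\leq L_0 .
\end{equation}
The constant $L_0$ depends neither on $i$ nor on $\delta$, because there are finitely many joints.

\begin{remark}\label{closed}
Suppose that the chains are finite and that $\tau_e$ is the period of the chain $e$. Then the residue after its last curve is zero, and no further state enters \eqref{eq}. Suppose also that $\sum\tau_e=-\per_t(\beta)$. For any solution of \eqref{eq}, formula \eqref{flow} and Lemma \ref{one} show that the auxiliary poles in all the discs $D_0$ vanish. We obtain a holomorphic map to $X_t$ from a compact curve of genus zero. If some residues vanish, this curve is reducible, and we keep the component containing the root.
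\end{remark}

\subsection{Uniform estimates}

A {\bf solution of depth $N$} is a choice of joints and states of levels $1,\dots,N+1$, with all $b_i\in2Q_i$, satisfying \eqref{eq} for $i\leq N$. Errors may grow exponentially along a chain. The next lemma says that they decay much faster in the direction of the root.

\begin{lemma}\label{unif}
There are constants $c,L>0$ such that the following holds for small $\delta$ and $\eps=L\delta$, as long as $t$ and all residues are at most $\delta$.
\begin{enumerate}
\item[(i)] A solution of depth $N$ at $\lambda_0$ extends holomorphically to all $\lambda$ with $|\lambda-\lambda_0|\leq cL^{-N}$ and all $y_{N+1}\in Y_{N+1}$, with the same joints and with $b_i\in3Q_i$. Moreover,
\[
\|\partial y_i/\partial\lambda\|\leq L^i,\qquad \|\partial y_i/\partial y_{N+1}\|\leq\eps^{N+1-i}\qquad(i\leq N).
\]
\item[(ii)] Suppose that $y_N=\Psi(y_{N+1})$, where $\Psi$ is holomorphic on $Y_{N+1}$, $\|\Psi'\|\leq2\eps$, and the resulting $b_{N+1}$ lies in $4Q_{N+1}$. For any finite continuation of the chains, the further joints can be chosen so that this relation and the equations \eqref{eq} for $i>N$ have a common solution. The new parameters $b_i$ lie within $O(\delta)$ of $Q_i$.
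\end{enumerate}
\end{lemma}

\begin{proof}
In (ii), the image of $\Psi$ has diameter $O(\delta)$. By \eqref{est}, the value of $\Phi_{N+1}$, hence $b_{N+2}\in K$, is known up to $O(\delta)$ before the joints of level $N+2$ are chosen. Choose them so that the balls $Q_{N+2}$ contain this approximate value. The map $y\mapsto\Phi_{N+1}(\lambda,\Psi(y),y_{N+2})$ sends $Y_{N+1}$ to itself, and its derivative is at most $2\eps L_0<\frac12$. Its fixed point $y_{N+1}=\Psi_{N+1}(y_{N+2})$ has derivative at most $2L_0\delta\leq\eps$. Now repeat.

For (i), perform the same elimination from level $1$ with the given joints. We get $y_i=\Psi_i(\lambda,y_{i+1})$ with $\|\partial\Psi_i/\partial y_{i+1}\|\leq\eps$. The numbers $a_i=\sup\|\partial\Psi_i/\partial\lambda\|$ satisfy $a_i\leq2L_0(1+a_{i-1})$, so $a_i\leq\frac12L^i$ for suitable $L$. The image of $\Psi_i$ is within $O(\delta)+c$ of the given state, so the next equation is defined. Substituting back gives the estimates.
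\end{proof}

\subsection{Prescribing points and classes}

Let $S$ be the semigroup generated by the classes $\beta+j\beta$, let $\Z S$ be the lattice it generates, and let $\cC\subset\Pic(X_0)_\R$ be the interior of the cone it spans. The closure of $\cC$ lies in the positive cone, apart from its vertex. All points of $\Z S$ which are {\bf deep} in $\cC$, that is, far enough from its boundary, belong to $S$.

Fix a small constant $c_1$. Consider the admissible $t$ with $|t|<c_1\delta$ such that $H^{1,1}(X_t)$ meets $\cC$. Let $U$ be the interior of this set among the admissible parameters. It is non-empty: take $\omega\in\cC$ and a general small admissible $t$ for which $\omega$ has type $(1,1)$. Then $H^{1,1}(X_t,\R)$ is transversal to $\Pic(X_0)_\R$ in $\Lambda'_\R$, so $t\in U$.

For $t\in U$ there is an infinite word whose partial sums stay at bounded distance from a ray in $\cC\cap H^{1,1}(X_t)$. Their periods are $O(|t|)$. We use this word for all $m$ chains.

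Let $\mathcal V_t\subset\P(TX_t)^r$ be the set of $r$-tuples of tangent lines at distance less than $c_1\delta$, in the total space of the family, from the tangent lines to $u$ at $w_1,\dots,w_r$.

\begin{proposition}\label{pin}
For suitable $c_1$ and small $\delta$ the following holds. Given $t\in U$, an element of $\mathcal V_t$, a real line $\ell\subset\C$ and $N\geq0$, there is a solution of depth $N$ whose root is tangent to the $r$ given lines, with
\[
\tau_2,\dots,\tau_m\in\ell,\qquad \sum\tau_e=-\per_t(\beta),\qquad|\tau_e|\leq\delta/2 .
\]
\end{proposition}

\begin{proof}
Let $\mu$ denote $b$, the $\tau_e$ subject to the two linear conditions, and $r$ points of $\P^1$ near the $w_i$. Let $T(\mu,y_1)$ be the tuple of tangent lines to the root at these points. At the central values, with $t=0$, the map $T$ is a submersion in $\mu$ by Proposition \ref{system}(c). Restrict $\mu$ to an affine slice on which the derivative is invertible. The bounds are uniform in $\ell$, and also in $y_1$ if the balls $Y_1$ were chosen small. Since $\partial T/\partial y_1=O(\delta)$, the derivative stays uniformly invertible when $y_1$ varies with $\mu$ as in Lemma \ref{unif}(i).

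For $N=0$, take $y_1$ central and solve for $\mu$. For small $c_1$ we get $|\tau_e|\leq\delta/4$. Given a solution of depth $N$, add one level by Lemma \ref{unif}(ii). This changes $T$ by $O(\delta\eps^N)$, or by $O(\delta^2)$ if $N=0$. We correct the error by a change of $\mu$ of the same order. Lemma \ref{unif}(i) allows this, because $\eps L$ is small.

The total change of $\mu$ is $O(\delta^2)$. In the step $N\geq i$ the state $y_i$ changes by $O(\eps^{N+1-i}+L^i\delta\eps^N)$. The sum over $N\geq i$ is $O(\delta)$. So the parameters $b_i$ stay in $2Q_i$, and the residues stay below $\delta$.
\end{proof}

From now on $\delta$ is fixed, with $\eps L<\frac12$.

\begin{lemma}\label{words}
In Proposition \ref{pin}, suppose that $\ell$ lies in the closure of $\per_t(\Z S)$. Let $\eta>0$ be small. Let $t'$ be close enough to $t$, and let $\gamma\in\Z S$ be deep enough in $\cC$, with $|\per_{t'}(\gamma)|<\eta$. Then the $m$ chains have finite continuations such that
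\begin{enumerate}
\item[(i)] their total class, with the root included, is $\gamma$;
\item[(ii)] the period of the chain $e$ on $X_{t'}$ is within $2\eta$ of $\tau_e$;
\item[(iii)] the periods of all terminal segments of the chains are at most $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Dirichlet's approximation theorem, $\Z S$ has arbitrarily deep points arbitrarily close to a ray in $\cC\cap H^{1,1}(X_t)$. So $\per_t(S)$ and $\per_t(\Z S)$ have the same closure. Let $\gamma^0\in S$ be the class of an initial part of the word covering $N+1$ levels. For $e\geq2$ choose $\gamma_e\in\gamma^0+S$ with $\per_t(\gamma_e)$ very close to $\tau_e$. Put $\gamma_1=\gamma-\sum_{e\geq2}\gamma_e$; for deep $\gamma$ it also lies in $\gamma^0+S$.

Write each $\gamma_e-\gamma^0$ as a word whose partial sums stay at bounded distance from the segment $[0,\gamma_e-\gamma^0]$. The bound depends only on $S$. Finally, omit the last curve of the first chain, which has the same class $\beta$ as the root. Now (i) and (ii) are clear, and the periods in (iii) are at most $\delta/2+2\eta+O(|t'|)$.
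\end{proof}

\section{Density of rational curves}\label{final}

\subsection{Charts}

\begin{definition}
A {\bf chart} of $M$ consists of a parameter $t\in U$, a monodromy operator taking the period of $M$ to that of $X_t$, a bimeromorphic map $M\dashrightarrow X_t$ as in Theorem \ref{torelli}, and a class $\omega\in\cC\cap H^{1,1}(X_t)$ which does not lie in $\Pic(X_t)_\R$.
\end{definition}

We use the monodromy operator to view $\omega$ and $\Z S$ as classes on $M$. Up to a constant factor, $\Omega_t$ and $\per_t$ then correspond to $\Omega$ and $\per$. The group $\per_t(\Z S)$ is not discrete. Indeed, otherwise the kernel of $\per_t$ on $\Pic(X_0)_\R$ would be rational, and $\omega$ would lie in $\Pic(X_t)_\R$. So its closure contains a real line $\ell$, and we always apply Proposition \ref{pin} with such a line.

Let $V_t\subset X_t^r$ be the projection of $\mathcal V_t$. The {\bf range} of a chart is the open set of $r$-tuples of points of $M$ at which the bimeromorphic map is biholomorphic and whose image lies in $V_t$.

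\begin{proposition}\label{charts}
There are charts with $\omega$ in any given neighbourhood of a boundary point of $\overline{\mathbb H}$. The union of the ranges of all charts is dense in $M^r$.
\end{proposition}

\begin{proof}
Since the Picard number is not maximal, any such neighbourhood contains another one, $\mathcal N$, disjoint from $\Pic(M)_\R$. The first assertion follows from Lemma \ref{ratner}, with $C=\overline\cC\cap\{q=1\}$.

By Lemma \ref{round}, there is $t_1\in U$ with $X_{t_1}$ round. Normalize all volumes to $1$ and let $\eta>0$. By Lemma \ref{ergodic} there are finitely many automorphisms $a_i$ of $X_{t_1}$ such that $\bigcup a_i^{-1}V_{t_1}$ has volume greater than $1-\eta$. Each $a_i$ extends to isomorphisms $X_t\to X_{a_i(t)}$ for $t$ near $t_1$. It preserves admissibility, because it acts by $\pm1$ on the transcendental lattice. So for admissible $t$ near $t_1$, all $a_i(t)$ lie in $U$, and $\bigcup a_i^{-1}V_{a_i(t)}\subset X_t^r$ has volume greater than $1-\eta$.

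Apply Lemma \ref{ratner} to this set of parameters $t$, to $\bigcup a_i^{-1}C$ and to $\mathcal N$. Each composition $M\dashrightarrow X_t\to X_{a_i(t)}$ then gives a chart. Bimeromorphic maps preserve the normalized volume. So the ranges of these charts cover a subset of $M^r$ of volume greater than $1-\eta$.
\end{proof}

\subsection{Non-maximal Picard number}\label{nonmax}

\begin{proof}[Proof of Theorem \ref{main} for non-maximal Picard number]
Let $h$ be an ample class, $d=b_2-2$ and $r=k+d$.

\step{1: choosing charts.} There are $d$ isotropic vectors in the closed positive cone which span a cone containing $h$ in its interior. By Proposition \ref{charts}, there are charts, numbered $1,\dots,d$, whose classes $\omega_1,\dots,\omega_d$ have the same property. Let $W_l'\subset M$ be the projection of the range of chart $l$ to the first factor. By Proposition \ref{charts} again, there is a chart, numbered $0$, whose range contains a tuple
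\[
(x_1,\dots,x_k,x'_1,\dots,x'_d),\qquad x_i\in W_i,\quad x'_l\in W'_l .
\]
After rescaling the classes $\omega_l$ by positive numbers, we have
\begin{equation}\label{sum}
h=\omega_0+\omega_1+\dots+\omega_d .
\end{equation}

\step{2: choosing roots.} For $l\geq1$ and each $N$, Proposition \ref{pin} gives a solution of depth $N$ in chart $l$ whose root passes through $x'_l$ in a fixed direction $v_l$. Vary its parameter $b^l$ as in Lemma \ref{unif}(i), keeping the residues and the last states fixed. The root sweeps out a smooth hypersurface germ through $x_l'$, because the derivative of this parametrization is $O(\delta)$-close to that of the immersion $(b,z)\mapsto u_b(z)$. Pass to a subsequence of depths $N$ along which the tangent hyperplanes at $x'_l$ converge to hyperplanes $T_l$.

The set $\mathcal V_t$ of chart $0$ is open. So we can choose in it a tuple of lines at our $r$ points such that the line at $x'_l$ lies neither in $T_l$ nor in $v_l^\bot$. For each $N$, take a solution of depth $N$ in chart $0$ whose root is tangent to these lines. At $x'_l$ the root $0$ has a node with the root $l$. It is transversal to the hypersurface swept out by the root $l$, uniformly for large $N$.

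\step{3: keeping the roots in contact.} Let the last states $y_{N+1}$ of all $d+1$ solutions vary. By Lemma \ref{unif}(i) the roots move by $O(\eps^N)$. The condition that the root $0$ meets the root $l$ near $x'_l$ is an equation on $b^l$ and on a point of each root. It is holomorphic, with bounded derivative, on a ball of radius $cL^{-N}$. Its derivative at the center is uniformly invertible. Since $\eps^N=o(L^{-N})$, Cauchy's estimates and the implicit function theorem solve it for large $N$. The solution $b^l$ is a holomorphic function of the last states, with derivative $O(\eps^N)$.

Collect the states of all $(d+1)m$ chains. We have obtained a relation $y_N=\Psi(y_{N+1})$ with
\[
\|\Psi'\|\leq\eps+O(\eps^NL^N).
\]
Fix $N$ so large that this is less than $\frac32\eps$, and that the root $0$ meets all the $W_i$ whatever the last states are.

\step{4: opening the new nodes.} We now replace the node at $x'_l$ by a neck with a very small residue $\sigma_l$, with the root $l$ on its $y$-side. Choose a Darboux chart of $M$ at $x'_l$, and add one more disc on each of the two roots in Lemma \ref{one}. The lemma applies at the present roots, since their linearized problems are still invertible. The gluing equations for the new necks reduce to the equations of Step 3 when $\sigma_l=0$, so they are non-degenerate.

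As $N$ is fixed, there is $\eta>0$ with the following property. If $|\sigma_l|<\eta$ and each $\tau_e$, in each chart, is changed by at most $2\eta$, then the equations of the new necks and of the first $N$ levels can still be solved in terms of the last states. Moreover, $\|\Psi'\|\leq2\eps$, $b_{N+1}\in 4Q_{N+1}$, and the root $0$ meets all the $W_i$. Here and below, residues and periods in all charts are measured by the form $\Omega$ of $M$.

\step{5: closing up.} Let $\Z S_l$ be the lattice of chart $l$. The tuples $(\gamma_0,\dots,\gamma_d)\in\bigoplus\Z S_l\otimes\R$ with $\sum\gamma_l\in\R h$ form a rational subspace. By \eqref{sum} it contains $(\omega_0,\dots,\omega_d)$. By Dirichlet's theorem it has integral points arbitrarily close to arbitrarily large multiples of this vector. Since $\per(\omega_l)=\per(h)=0$, we get arbitrarily deep classes $\gamma_l\in\Z S_l$ with
\[
|\per(\gamma_l)|<\eta,\qquad\sum_{l=0}^d\per(\gamma_l)=0 .
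\]

Continue the chains in chart $l$ by Lemma \ref{words}, with total class $\gamma_l$. Replace each $\tau_e$ by the period of its chain, and put $\sigma_l=\per(\gamma_l)$. By Step 4 and Lemma \ref{unif}(ii), applied to all the chains at once, all gluing equations have a solution. The residue entering each curve, minus the residues leaving it, equals the period of this curve. For the curves of the chains this is \eqref{flow}. For the root $l\geq1$ it is the definition of $\sigma_l$, and for the root $0$ it is the equality $\sum\per(\gamma_l)=0$. So all auxiliary poles vanish, as in Remark \ref{closed}.

We have glued a compact curve of genus zero, whose parts map to bimeromorphic models of $M$. They are glued where these models are isomorphic to $M$. On the component containing the root $0$ we get a meromorphic, hence holomorphic, map $\P^1\to M$. Its image meets every $W_i$.

Finally, vary the parameter $b$ of the root $0$ slightly, keeping the joints. The solution persists. The states $y_{N+1}$ have derivative $O(L^N)$ in $b$, which contributes $O(\eps^NL^N)$ to the derivative of the root. So, with $N$ large and $\eta$ small, this derivative is close to that of $u_b$, and our curves cover a divisor.
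\end{proof}

\subsection{Maximal Picard number}\label{max}

\begin{proof}[Proof of Theorem \ref{main} for maximal Picard number]
{\bf Step 1: twists.} The Picard number is at least $5$, so there is a non-zero isotropic class $f\in\Pic(M)$. The squares of MBM classes are bounded, so only finitely many walls separate $f$ from an ample class. By Theorem \ref{mbm}, after passing to a birational model we may assume that $f$ is nef. Let $\pi\colon M\to\P^n$ be its fibration.

Holomorphic $1$-forms on the base act on the fibers by translations. Let $(v_{ij})$ be a cocycle generating $H^1(\Omega^1_{\P^n})$, for a cover by open sets $B_i$. Regluing the sets $\pi^{-1}(B_i)$ by $x_i=x_j+sv_{ij}$ gives the Shafarevich-Tate family $M_s$, $s\in\C$. We use the following facts from \cite{AR} and \cite{SV}. The $M_s$ are hyperk\"ahler, with periods $\Omega+sf$ after normalization. There is a lattice $\Lambda_0\subset\C$ such that for $s\in\Lambda_0$ one can find $1$-forms $c_i^s$ on $B_i$ for which $sv_{ij}-c_i^s+c_j^s$ acts trivially. We choose $c_i^s$ additive in $s$, and extend it $\R$-linearly to $s\in\C$.

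Fix a multisection of $\pi$, of degree $d$. For $\nu\equiv1\pmod d$ it defines a rational map $[\nu]\colon M\dashrightarrow M$. On a smooth fiber this is multiplication by $\nu$, for any origin for which the points of the multisection sum to zero. If $s\in\frac1\nu\Lambda_0$, the local maps $x_i\mapsto[\nu](x_i-c_i^s)$ agree. They define a meromorphic map
\[
\varphi_s\colon M_s\dashrightarrow M,
\]
which is finite on the smooth fibers. In particular, such an $M_s$ has maximal Picard number.

\step{2: a very general twist.} Make the constructions of Sections \ref{nodes} and \ref{chains} with $\Lambda'=\Lambda$ and $r=k$. Choose $s_0$ so that the period plane of $M_{s_0}$ contains no non-zero rational vector. This excludes countably many real lines. The relative cycle spaces have countably many components. So, excluding countably many further points, we may assume that the graph of the bimeromorphic map in any chart of $M_{s_0}$ deforms to all nearby $s$. This gives maps $M_s\dashrightarrow X_{t(s)}$ which converge to the given one wherever it is biholomorphic.

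By Proposition \ref{charts}, the range of some chart of $M_{s_0}$ contains points $x_1,\dots,x_k$ in smooth fibers, with $\pi(x_a)\in\pi(W_a)$. Near $x_a$, identify $M_{s_0}$ with a family of abelian varieties by $x_i\mapsto x_i-c_i^{s_0}$ and an origin as in Step 1. The derivative $\nabla$ then projects the tangent space at $x_a$ onto that of the fiber. Choose in $\mathcal V_t$ lines at the $x_a$ whose projections generate dense one-parameter subgroups.

By \eqref{line} and compactness, there is a neighbourhood of these lines with the following property. Consider any compact family of discs tangent to lines in this neighbourhood. If $\nu$ is large and $s\in\frac1\nu\Lambda_0$ is close to $s_0$, the image under $\varphi_s$ of each disc near $x_a$ meets $W_a$.

\step{3: closing up.} By Proposition \ref{pin}, take a solution of depth $N$ whose root is tangent to our lines. Take $N$ so large that the tangent lines stay well inside the above neighbourhood for all values of the last states. Choose $\eta$ much smaller than $cL^{-N}$. Then take $\nu\equiv 1\pmod d$ large and $s\in\frac1\nu\Lambda_0$ close to $s_0$.

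The parameter $t'=t(s)$ lies in $U$, and $H^{1,1}(X_{t'})$ is rational. So there are arbitrarily deep $\gamma\in\Z S$ with $\per_{t'}(\gamma)=0$. Lemmas \ref{words} and \ref{unif} and Remark \ref{closed} give a rational curve in $X_{t'}$, hence in $M_s$, with tangent lines in our neighbourhood. As in Subsection \ref{nonmax}, its deformations cover a divisor. Near the points $x_a$ these curves lie in a compact family of discs independent of $s$. By Step 2, the image of the curve under $\varphi_s$ meets every $W_a$. Since $\varphi_s$ is finite on the smooth fibers, the deformations of this image also cover a divisor.
\end{proof}

\end{document}
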